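\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\norm}[1]{\|#1\|}

\begin{document}

\title{Large Banach--Mazur Distances between Unconditional Spaces from Fusion Frame Norms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Banach--Mazur distance between two $n$-dimensional normed spaces can be of order $n$, but it is $O(\sqrt n)$ when both norms are invariant under permutations and sign changes of the coordinates. It has been conjectured that sign changes alone force a bound close to $\sqrt n$. This work disproves the conjecture. For every $\delta>0$ and all large $n$ we construct two $1$-unconditional norms on $\RR^n$ whose distance is at least $n^{23/45-\delta}$.

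The norms come from the sparsity model for fusion frames, in which a vector is small if it can be assembled from few members of a prescribed family of overlapping subspaces. Our subspaces are spanned by the cells of a bounded number of random partitions of the coordinates. To any isomorphism between the two spaces we attach a pair of random variables, and the lower bound then follows from a short list of entropy inequalities.
\end{abstract}

\section{Introduction}

\IEEEPARstart{T}{he} Banach--Mazur distance measures how well one normed space can be matched to another by a linear map. John's theorem bounds it by $n$ in dimension $n$ \cite{John}, and Gluskin showed with random polytopes that this order is attained \cite{Gluskin}. Symmetry changes the answer. Tomczak-Jaegermann proved that any two spaces with $1$-symmetric bases are within distance $C\sqrt n$ \cite{TJ83}.

Between these two classes lie the $1$-unconditional spaces, whose norms depend only on the absolute values of the coordinates. Let $\Delta_n$ be the largest distance between two such spaces of dimension $n$. The pair $\ell_1^n,\ell_2^n$ and a 1986 theorem of Lindenstrauss and Szankowski \cite{LS86} give
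\[
\sqrt n\le\Delta_n\le C_\delta\, n^{2/3+\delta}\qquad\text{for every }\delta>0.
\]
The true order has been conjectured to be close to $\sqrt n$; see the discussion of the Banach--Mazur compactum in \cite{GM01}. To our knowledge, it was not even known whether $\Delta_n/\sqrt n$ is unbounded.

In this paper we show that the conjecture fails by a power of the dimension:
\[
\Delta_n\ge n^{\frac12+\frac1{90}-o(1)}.
\]
The examples are built on the model of Boufounos, Kutyniok and Rauhut \cite{BKR}. They call a signal sparse if it occupies few subspaces of a fusion frame, however dense it is inside them, and they measure this by minimizing a mixed norm subject to linear constraints. We use the optimal value of such a minimization as a norm, and we design the overlaps of the subspaces so that no linear map respects both of two given notions of sparsity.

The rest of this section explains the mechanism and fixes notation. Section~\ref{sec:background} reviews distances, fusion frames and entropy. Section~\ref{sec:model} defines the spaces, states the main results and compares them with earlier work. Section~\ref{sec:det} proves the lower bound under deterministic hypotheses on the subspaces, and Section~\ref{sec:prob} shows that random subspaces satisfy these hypotheses. We end with a discussion of what remains open.

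\subsection{Motivation}

The following picture is informal and is not used in the proofs. Since the signs of a test vector can be chosen at random, an operator between unconditional spaces cannot rely on more than square-root cancellation. What it can choose is the position of its large entries. A dense matrix spreads every vector out. A sparser matrix can place its rows and columns on coordinate sets that the two norms charge little for.

Our spaces are designed to penalize each choice. If the matrix is very dense, its inverse sends a vector from a small subspace of the second space to an expensive vector of the first. If it is very sparse, the same happens to a large subspace that is a sum of small ones. At intermediate densities each row is forced into a few subspaces of the first space. That alignment lets us find a cheap vector whose image is concentrated, and the second norm gives no discount for this concentration.

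\subsection{Notation}

We write $[n]=\{1,\ldots,n\}$ and $s_+=\max\{s,0\}$. For $\Lambda\subseteq[n]$, the indicator vector is $\one_\Lambda$, the subspace of vectors supported in $\Lambda$ is $\RR^\Lambda$, and the restriction of $x$ is $x|_\Lambda$. The \emph{cells} of a map are its nonempty level sets.

\section{Background}
\label{sec:background}

\subsection{Distances and Unconditional Norms}

For normed spaces $X$ and $Y$ of the same finite dimension,
\[
d(X,Y)=\min\{\norm{T}\,\norm{T^{-1}} : T:X\to Y\text{ linear and invertible}\}.
\]
A norm on $\RR^n$ is \emph{$1$-unconditional} if it is invariant under sign changes of the coordinates. Such a norm is monotone in the absolute values of the coordinates, and its dual norm is again $1$-unconditional.

We need one classical estimate (cf.\ \cite[Sec.~1.d]{LT}). If $X$ and $Y$ are $1$-unconditional and $T=(T_{vu}):X\to Y$, then
\begin{equation}\label{eq:square}
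\Big\|\Big(\big(\textstyle\sum_u T_{vu}^2x_u^2\big)^{1/2}\Big)_{v}\Big\|_Y\le\sqrt3\,\norm{T}\,\norm{x}_X .
\end{equation}
Indeed, by Khintchine's inequality the $v$th coordinate on the left is at most $\sqrt3\,\EE|\sum_u\xi_uT_{vu}x_u|$, where the $\xi_u$ are independent random signs. Monotonicity and convexity of the norm of $Y$ then give \eqref{eq:square}.

\subsection{Fusion Frames}

A fusion frame for $\RR^n$ is a finite family of positively weighted subspaces that together span $\RR^n$ \cite{CKL,BKR}. We use only coordinate subspaces, so our fusion frames have the form $\cW=(\RR^{C_j},w_j)_j$, where the sets $C_j$ cover $[n]$. Minimizing the weighted mixed $\ell_{\infty,1}$ norm of \cite{BKR} over all representations of a vector gives
\begin{equation}\label{eq:fusion}
\norm{x}_\cW=\min\Big\{\sum_jw_j\norm{x_j}_\infty : x=\sum_jx_j,\ x_j\in\RR^{C_j}\Big\}.
\end{equation}
This norm is $1$-unconditional, and its dual norm is
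\begin{equation}\label{eq:dual}
\norm{y}_{\cW}^*=\max_j\, w_j^{-1}\,\norm{y|_{C_j}}_1 .
\end{equation}

\subsection{Entropy}

Throughout, $q=n^{1/90}$, which need not be an integer. We write $h(Z)$ and $h(Z|W)$ for Shannon entropy and conditional entropy in base $q$, and $I(Z;W)=h(Z)-h(Z|W)$ for mutual information. Thus a uniform element of $[n]$ has entropy $90$. We use only the chain rule, nonnegativity, the bound of entropy by the logarithm of the number of values, and the fact that conditioning does not increase entropy.

\section{Unconditional Spaces from Fusion Frames}
\label{sec:model}

\subsection{The Partitions}

Fix $\varepsilon\in(0,1)$ and let $m=\lceil400/\varepsilon\rceil$. A map has \emph{length} $t$ if it takes values in $[\lceil q^t\rceil]$. Families of maps are counted with multiplicity.

\begin{definition}\label{def:spread}
A family of maps of length $t$ on a set $\Omega$ is \emph{spreading} if, for every nonempty $\Lambda\subseteq\Omega$, fewer than $m$ of its members $f$ satisfy
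\[
|f(\Lambda)|<q^{-\varepsilon}\min\{|\Lambda|,q^t\}.
\]
\end{definition}

\begin{definition}\label{def:adm}
An \emph{admissible system} consists of spreading families with the following parameters, where $t$ runs over the multiples of $\varepsilon$ in $[0,140]$:
\[
\begin{array}{c|c|c|c|c}
\text{family}&\text{domain}&\text{length}&\text{number of maps}&\text{size of each cell}\\ \hline
\cD&[n]&44&m&\le2q^{46}\\
\cR&[n]&40&m^2&\\
\cA&[n]&74&m^3&\le2q^{16}\\
\cF&[\lceil q^{74}\rceil]&34&m^3&\le4q^{40}\\
\cH_t&[n]&t&m^8&
\end{array}
\]
We also require that a cell of any $D\in\cD$ and a cell of any $R\in\cR$ have at most $2q^6$ points in common. We put $\cB=\{f\circ A: f\in\cF,\ A\in\cA\}$.
\end{definition}

A cell of $B=f\circ A$ is a union of cells of $A$, and it has at most $8q^{56}$ points. The families $\cH_t$ serve only to produce test vectors.

\subsection{The Two Norms}

Let $\cW_1$ be the fusion frame formed by all cells of all $R\in\cR$, each with weight $1$. Let $\cW_2$ be formed by all cells of all $A\in\cA$, with weight $q^{18}$, together with all cells of all $B\in\cB$, with weight $q^{56}$. The spaces $X$ and $Y$ are $\RR^n$ with the norms
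\begin{equation}\label{eq:XY}
\norm{x}_X=\max\Big\{\norm{x}_{\cW_1},\ \max_{D\in\cD}\ \max_{C\text{ a cell of }D}\norm{x|_C}_1\Big\},
\qquad
\norm{y}_Y=\norm{y}_{\cW_2}.
\end{equation}
Both norms are $1$-unconditional. Per coordinate, $Y$ charges about $q^2$ times more for a small cell than for a large one.

\subsection{Main Results}

The first result is deterministic.

\begin{theorem}\label{thm:det}
There is an absolute constant $C$ such that, for every $\varepsilon\in(0,1)$ and $n\ge n_0(\varepsilon)$, the spaces \eqref{eq:XY} of every admissible system satisfy
\[
d(X,Y)\ge q^{46-C\varepsilon}.
\]
\end{theorem}

The second shows that its hypothesis is typical.

\begin{theorem}\label{thm:prob}
Fix $\varepsilon\in(0,1)$. If all maps in the table of Definition~\ref{def:adm} are chosen independently and uniformly at random, then they form an admissible system with probability tending to $1$ as $n\to\infty$.
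\end{theorem}

Since $q^{46}=n^{23/45}$, the two statements together give our main result.

\begin{theorem}\label{thm:main}
For every $\delta>0$ and all sufficiently large $n$, there are $n$-dimensional spaces $X$ and $Y$ with $1$-unconditional bases such that
\[
d(X,Y)\ge n^{23/45-\delta}.
\]
In particular, $\Delta_n\ge n^{0.51}$ for all sufficiently large $n$.
\end{theorem}

\subsection{Relation with Previous Work}

The closest results are the upper bounds of \cite{TJ83} and \cite{LS86} quoted in the introduction. Davis, Milman and Tomczak-Jaegermann obtained bounds of order $\sqrt n$ under type assumptions \cite{DMT}. The monograph \cite{TJbook} and the recent survey \cite{LaSz} give broader accounts of the subject.

Distances beyond $\sqrt n$ are known when only one of the two spaces is unconditional. Szarek found spaces at distance $c\sqrt n\log n$ from $\ell_\infty^n$ \cite{Szarek}. Tikhomirov raised the exponent to $5/9$ \cite{Tikh}, and there has been further progress in 2026 \cite{Fr,FNY}. These results place no unconditionality requirement on the second space, so they do not bound $\Delta_n$.

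The use of random spaces for this kind of problem is due to Gluskin \cite{Gluskin}. His argument takes a union bound over a net of operators. Here the union bound runs over subsets of coordinates, and operators are treated deterministically.

From \cite{BKR} we take the sparsity model and the mixed-norm minimization, with $\ell_\infty$ in place of $\ell_2$ inside each subspace. We do not use the recovery theorems of that paper. Norms of the same kind on overlapping groups of coordinates also appear in statistics \cite{JOV}.

Two further tools are standard, and we reprove them in the form we need. Passing to a nearly uniform subset, so that counts behave like entropies, follows Alon, Newman, Shen, Tardos and Vereshchagin \cite{ANSTV}. Lemma~\ref{lem:spread} is a version of the usual probabilistic construction of dispersers (cf.\ \cite{RT}).

\subsection{Extensions}

The proof uses invertibility only through the diagonal of $TT^{-1}$. It therefore gives $\norm{T}\norm{S}\ge q^{46-C\varepsilon}$ for any $T:X\to Y$ and $S:Y\to X$ such that all diagonal entries of $TS$ equal $1$.

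\section{The Deterministic Lower Bound}
\label{sec:det}

In this section we prove Theorem~\ref{thm:det}. Fix an admissible system and an isomorphism $T:X\to Y$, and let $S=T^{-1}$. We normalize so that $\norm{T}=1$. We may assume $\norm{S}\le n$, since otherwise there is nothing to prove.

Terms written $o(1)$ tend to zero as $n\to\infty$ with $\varepsilon$ fixed, uniformly in the system and in $T$. For real numbers we write $s\lesssim s'$ if $s\le s'+C'\varepsilon$ for an absolute constant $C'$ and all $n\ge n_0(\varepsilon)$. We write $s\approx s'$ if $s\lesssim s'\lesssim s$. \emph{These symbols denote additive errors.} By enlarging $C$ in the theorem, we may assume that $\varepsilon$ is below any fixed absolute constant.

\subsection{From an Isomorphism to a Pair of Random Variables}

Let $U$ and $V$ be the two coordinate maps on $[n]^2$. The first indexes coordinates of $X$, and the second indexes coordinates of $Y$. The \emph{basic labels} are the following maps on $[n]^2$:
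\[
U,\quad V,\quad D(U),\quad R(U),\quad A(V),\quad B(V),\quad H(U),\quad H(R(U)),
\]
where $D\in\cD$, $R\in\cR$, $A\in\cA$, $B\in\cB$ and $H\in\bigcup_t\cH_t$. We abbreviate $D(U),R(U),A(V),B(V)$ to $D,R,A,B$. A \emph{label} is a set of basic labels, possibly empty, regarded as a single map. The number of labels depends only on $\varepsilon$.

Given a nonempty $E\subseteq[n]^2$, we view labels as random variables under the uniform distribution on $E$.

\begin{lemma}\label{lem:regular}
Every nonempty $E_0\subseteq[n]^2$ has a subset $E$ with $|E|\ge n^{-o(1)}|E_0|$ and the following property. For all labels $Z,W$ and every cell $F$ of $W$ in $E$,
\begin{equation}\label{eq:regular}
|Z(F)|=q^{h(Z|W)+o(1)}.
\end{equation}
\end{lemma}

\begin{IEEEproof}
Let $L$ be the number of labels and put $\eta=(1+2\log_2n)^{-L}$. By the pigeonhole principle there are a set $E_1\subseteq E_0$ with $|E_1|\ge\eta|E_0|$ and powers of two $d_W$ such that, for every label $W$, each cell of $W$ in $E_0$ that meets $E_1$ has size in $[d_W,2d_W)$. There are at most $|E_0|/d_W$ such cells.

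Starting from $E_1$, repeatedly delete any cell of any label $W$ that has fewer than $\eta d_W/(2L)$ remaining points. Each cell is deleted at most once, so at most $\eta|E_0|/2$ points are lost. Let $E$ be the remaining set.

Every cell of $W$ in $E$ has size between $\eta d_W/(2L)$ and $2d_W$. Hence $h(W)=\log_q(|E|/d_W)+o(1)$. A cell $F$ of $W$ is the disjoint union of $|Z(F)|$ cells of $(Z,W)$. Therefore $|Z(F)|=q^{o(1)}d_W/d_{(Z,W)}$, which is \eqref{eq:regular}.
\end{IEEEproof}

We apply this to a set of positions at which both $T$ and $S$ have large entries.

\begin{lemma}\label{lem:extract}
There are $\alpha,\beta>0$ and a set $E\subseteq[n]^2$ satisfying \eqref{eq:regular} such that $|T_{vu}|\ge\alpha$ and $|S_{uv}|\ge\beta$ for all $(u,v)\in E$, and
\[
h(V)=90-o(1),\qquad \alpha\beta\ge q^{-h(U|V)-o(1)}.
\]
\end{lemma}

\begin{IEEEproof}
The standard basis vectors have norm $1$ in $X$ and norm $q^{18}$ in $Y$. Hence $|T_{vu}|\le1$ and $|S_{uv}|\le n^2$.

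For each $v$ we have $\sum_uT_{vu}S_{uv}=1$. The terms with $|T_{vu}S_{uv}|\ge1/(2n)$ therefore have absolute sum at least $1/2$. They satisfy $|T_{vu}|\ge1/(2n^3)$ and $|S_{uv}|\ge1/(2n)$. So they fall into $J=O(\log^2n)$ classes of the form
\[
\alpha\le|T_{vu}|<2\alpha,\qquad\beta\le|S_{uv}|<2\beta,
\]
with $\alpha$ and $\beta$ powers of two.

For each $v$, some class contributes at least $1/(2J)$ to the absolute sum. One class does so for at least $n/J$ values of $v$. For each of these values, that class contains at least $s=\lceil1/(8J\alpha\beta)\rceil$ pairs $(u,v)$. Keep exactly $s$ of them for each such $v$, and call the resulting set $E_0$.

Lemma~\ref{lem:regular} gives $E\subseteq E_0$ with $|E|\ge sn^{1-o(1)}$. Then $|V(E)|\ge|E|/s\ge n^{1-o(1)}$, so \eqref{eq:regular} yields $h(V)=90-o(1)$. Also $h(U|V)\ge\log_q(|E|/n)\ge\log_qs-o(1)$. Since $\alpha\beta s\ge1/(8J)$, the last claim follows.
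\end{IEEEproof}

From now on all entropies refer to this set $E$. Define
\[
b=h(U|V),\qquad P=\log_q\frac{\norm{T}}{\alpha},\qquad Q=\log_q\frac{\norm{S}}{\beta},\qquad\Gamma=P+Q-b.
\]
By Lemma~\ref{lem:extract}, $\norm{T}\norm{S}\ge q^{\Gamma-o(1)}$. It therefore suffices to prove
\begin{equation}\label{eq:goal}
\Gamma\gtrsim46.
\end{equation}

The variable $V$ has nearly full entropy, but $U$ need not. We keep track of this through
\[
\sigma=\min\Big\{46,\ \max_{D\in\cD}h(U|D)\Big\}.
\]
The lengths and cell sizes in Definition~\ref{def:adm}, together with $h(V)\approx90$, give for all $A,B,D,R$
\begin{equation}\label{eq:basic}
h(A)\approx74,\qquad h(B)\approx34,\qquad h(U|D)\lesssim\sigma,\qquad h(U|D,R)\lesssim6 .
\end{equation}
We have $h(R)\ge h(R|D)=h(U|D)-h(U|D,R)$ for every $D$, and $h(U|B)\ge h(R|B)+h(U|R,V)$. Hence, for all $R$ and $B$,
\begin{equation}\label{eq:RB}
h(R)\gtrsim\sigma-6,\qquad h(R|B)\gtrsim\sigma-40,\qquad h(U|B)\gtrsim\sigma-40+b-h(R|V).
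\end{equation}

\subsection{Test Inequalities and Generic Labels}

For a label $W$ put
\begin{align*}
N_X(W)&=\max\Big\{\min_{R\in\cR}h(R|W),\ \max_{D\in\cD}h(U|D,W)\Big\},\\
N_Y(W)&=\min\Big\{18+\min_{A\in\cA}h(A|W),\ 56+\min_{B\in\cB}h(B|W)\Big\}.
\end{align*}
By \eqref{eq:basic},
\begin{equation}\label{eq:NY}
N_Y(W)\approx\min\Big\{92-\max_AI(A;W),\ 90-\max_BI(B;W)\Big\},
\quad\text{so}\quad 90-I(V;W)\lesssim N_Y(W)\lesssim90.
\end{equation}

\begin{lemma}\label{lem:tests}
For every label $W$,
\begin{align}
P&\gtrsim N_Y(W)-N_X(W)+\tfrac12h(U|V,W),\label{eq:T1}\\
Q&\gtrsim N_X(W)-N_Y(W)+\tfrac12h(V|U,W),\label{eq:T2}\\
Q&\gtrsim\big[h(V|W)-N_Y(W)\big]-\big[h(U|W)-N_X(W)\big]+\tfrac12h(U|V,W).\label{eq:T3}
\end{align}
\end{lemma}

\begin{IEEEproof}
Take a cell $F$ of $W$ in $E$, and let $x=\one_{U(F)}$ and $y=\one_{V(F)}$. We claim that
\begin{equation}\label{eq:norms}
\begin{aligned}
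\log_q\norm{x}_X&\approx N_X(W),&\qquad\log_q\norm{x}_{X^*}&\approx h(U|W)-N_X(W),\\
\log_q\norm{y}_Y&\approx N_Y(W),&\log_q\norm{y}_{Y^*}&\approx h(V|W)-N_Y(W).
\end{aligned}
\end{equation}

Let $Z\in\cD\cup\cR$. By \eqref{eq:regular}, the set $U(F)$ meets $q^{h(Z|W)+o(1)}$ cells of $Z$, and it meets each of them in $q^{h(U|Z,W)+o(1)}$ points. These two entropies add up to $h(U|W)$.

Covering $U(F)$ by the cells of the best $R$ gives the upper bound on $\norm{x}_X$ in \eqref{eq:norms}. For the dual norm there are two estimates. First, $\norm{\cdot}_X\ge\norm{\cdot}_{\cW_1}$ and \eqref{eq:dual} give $\log_q\norm{x}_{X^*}\lesssim\max_Rh(U|R,W)$. Second, a vector in the unit ball of $X$ has $\ell_1$ norm at most $1$ on each cell of each $D$, so $\log_q\norm{x}_{X^*}\lesssim\min_Dh(D|W)$. The smaller of these two bounds equals $h(U|W)-N_X(W)$.

In the same way, covering $V(F)$ by the cells of one $A$ or one $B$ gives the upper bound on $\norm{y}_Y$, and \eqref{eq:dual} gives the upper bound on $\norm{y}_{Y^*}$. The four lower bounds follow from the upper bounds, because $\norm{x}_X\norm{x}_{X^*}\ge|U(F)|$ and $\norm{y}_Y\norm{y}_{Y^*}\ge|V(F)|$. This proves \eqref{eq:norms}.

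Each $v\in V(F)$ belongs to $q^{h(U|V,W)+o(1)}$ pairs of $F$. Hence
\[
\Big(\sum_uT_{vu}^2x_u^2\Big)^{1/2}\ge\alpha\,q^{h(U|V,W)/2-o(1)}\,y_v\qquad\text{for all }v.
\]
Together with \eqref{eq:square} and \eqref{eq:norms} this gives \eqref{eq:T1}. The same argument for $S:Y\to X$ and the vector $y$ gives \eqref{eq:T2}. For the transpose $S^{\mathsf T}:X^*\to Y^*$ and the vector $x$, it gives \eqref{eq:T3}.
\end{IEEEproof}

The spreading property supplies good choices of $W$. Let $f$ belong to one of our families, of length $t$, and suppose that $Z$ and $f(Z)$ are basic labels. We call $f(Z)$ \emph{generic over} a label $W$ if
\[
\big|\,h(f(Z)|W)-\min\{t,h(Z|W)\}\,\big|\le3\varepsilon .
\]

\begin{lemma}\label{lem:generic}
For large $n$, the following choices are possible.
\begin{itemize}
\item[(i)] A label $D\in\cD$ generic over any one prescribed label.
\item[(ii)] A label $R\in\cR$ generic over any $m+1$ prescribed labels.
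\item[(iii)] A label $A\in\cA$ generic over any $m^2+1$ prescribed labels. Likewise, for a given $A$, a label $B=f(A)$ with $f\in\cF$.
\item[(iv)] For any real $t\in[0,136]$ and $Z\in\{U\}\cup\cR$, a basic label $H$ that is a function of $Z$, has $h(H)\lesssim t$, and is generic with parameter $t$ over any $m^7$ prescribed labels. We call it a \emph{$t$-hash} of $Z$.
\end{itemize}
\end{lemma}

\begin{IEEEproof}
We always have $h(f(Z)|W)\le\min\{t,h(Z|W)\}+o(1)$. Apply Definition~\ref{def:spread} to $\Lambda=Z(F)$, where $F$ is one cell of $W$ in $E$. By \eqref{eq:regular}, all but at most $m-1$ members of the family satisfy
\[
h(f(Z)|W)\ge\min\{t,h(Z|W)\}-\varepsilon-o(1).
\]
In each of (i)--(iv), the size of the family exceeds $m-1$ times the number of prescribed labels. In (iv) we first round $t$ down to a multiple of $\varepsilon$.
\end{IEEEproof}

Every application of (iv) below involves at most $1+|\cD|+|\cR|+|\cA|+|\cB|\le m^7$ labels.

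\subsection{Lower Bounds for the Inverse}

Put $g(s)=\min\{s,s/2\}$, so that $g(s)=\frac12s_+-(-s)_+$. We test $S$ on the cells of $\cD$, $\cA$ and $\cB$ in turn.

\begin{lemma}\label{lem:QD}
We have
\begin{equation}\label{eq:Q0}
Q\gtrsim g(b-44).
\end{equation}
\end{lemma}

\begin{IEEEproof}
Choose $D$ generic over $V$, so that $h(D|V)\approx\min\{44,b\}$. Then
\[
h(V|D)=h(V)+h(D|V)-h(D)\gtrsim90-(44-b)_+,\qquad h(U|V,D)\approx(b-44)_+ .
\]
Moreover, $N_X(D)\ge h(U|D)$ and $N_Y(D)\lesssim90$. Apply \eqref{eq:T3} with $W=D$.
\end{IEEEproof}

\begin{lemma}\label{lem:QA}
There is $R_0\in\cR$ such that, with $r=h(R_0)$ and $\rho=h(R_0|V)$,
\begin{equation}\label{eq:Q1}
Q\gtrsim\min\{\rho,\ r-16\}-2.
\end{equation}
Furthermore,
\begin{equation}\label{eq:Q2}
Q\gtrsim\tfrac12(b-44)+\tfrac12\min\{\sigma-16,\ b-44\}-2.
\end{equation}
\end{lemma}

\begin{IEEEproof}
Choose $A$ generic over every $Z\in\{U\}\cup\cR$. For each such $Z$,
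\begin{equation}\label{eq:ZA}
h(Z|A)=h(Z)+h(A|Z)-h(A)\approx\min\{h(Z),\ h(Z|V)+16\}.
\end{equation}
We apply \eqref{eq:T2} with $W=A$, noting that $N_Y(A)\le18$. Let $R_0$ minimize $h(R|A)$. Then $N_X(A)\ge h(R_0|A)$, and \eqref{eq:ZA} gives \eqref{eq:Q1}.

For \eqref{eq:Q2}, take $D$ with $h(U|D)\ge\sigma$, so that $h(U)\ge h(D)+\sigma$. We have
\[
N_X(A)\ge h(U|D,A)\ge h(U|A)-h(D),\qquad h(V|U,A)\approx b+16-h(U|A).
\]
By \eqref{eq:T2} and \eqref{eq:ZA},
\[
Q\gtrsim\tfrac12h(U|A)-h(D)+\tfrac12b-10
\gtrsim\tfrac12\min\{h(D)+\sigma,\ b+16\}-h(D)+\tfrac12b-10 .
\]
The right side decreases in $h(D)$, and $h(D)\lesssim44$. Replacing $h(D)$ by $44$ gives \eqref{eq:Q2}.
\end{IEEEproof}

We keep $R_0$, $r$ and $\rho$ fixed for the rest of the section.

\begin{lemma}\label{lem:QB}
For every $A\in\cA$,
\begin{equation}\label{eq:Q3}
Q\gtrsim b-h(U|A)+\sigma-46.
\end{equation}
\end{lemma}

\begin{IEEEproof}
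Put $t=h(U|A)+46-\sigma$, so that $b\le t\le136$. Choose $B=f(A)$ generic over every $R\in\cR$. By \eqref{eq:basic} and \eqref{eq:RB},
\[
h(R,B)\approx\min\{h(R)+34,\ h(R,A)\}\gtrsim\min\{\sigma+28,\ 74\}=\sigma+28 .
\]
Since $h(U,B)\le h(U,A)\approx74+h(U|A)$, it follows that $h(U|R,B)\lesssim t$ for every $R$.

Let $H$ be a $t$-hash of $U$ that is generic over $V$ and over every pair $(R,B)$ with $R\in\cR$. Put $W=(B,H)$. Then $h(U|R,W)=h(U|R,B)-h(H|R,B)\approx0$ for every $R$. Hence
\[
h(U|W)-N_X(W)\le\max_Rh(U|R,W)\approx0 .
\]
On the other side, $N_Y(W)\le56$ and
\[
h(V|W)=h(V|B)+h(H|V)-h(H|B)\gtrsim56+b-t .
\]
Now \eqref{eq:T3} gives $Q\gtrsim b-t$, as claimed.
\end{IEEEproof}

\subsection{Lower Bounds for the Operator}

For the empty label, \eqref{eq:basic}--\eqref{eq:NY} give $N_X(\emptyset)\lesssim r+6$ and $N_Y(\emptyset)\approx90$. Thus \eqref{eq:T1} yields
\begin{equation}\label{eq:P0}
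P\gtrsim84-r+\tfrac12b .
\end{equation}
The remaining tests use labels with $N_X(W)\approx0$. They correspond to subsets of a single cell of $\cR$ that meet every cell of $\cD$ in few points. Write $\cZ=\{V\}\cup\cD\cup\cA\cup\cB$.

\begin{lemma}\label{lem:P1}
Let $\lambda=\max\{\sigma,40\}$. Then
\begin{align}
P&\gtrsim90+g(b-\lambda),\label{eq:P1}\\
P&\gtrsim\min\Big\{90-(40-b)_+,\ \ 92-\lambda+\min_Ah(U|A),\ \ 90-\lambda+\min_Bh(U|B)\Big\}.\label{eq:P2}
\end{align}
\end{lemma}

\begin{IEEEproof}
Choose $R$ generic over $V$ and over every $D\in\cD$. Then choose a $(\lambda-40)$-hash $H$ of $U$ generic over $(Z,R)$ for every $Z\in\cZ$. Put $W=(R,H)$. We have $h(W)\lesssim\lambda$, and by the chain rule
\begin{equation}\label{eq:WZ}
h(W|Z)\approx\min\{h(R|Z)+\lambda-40,\ h(U|Z)\}\qquad(Z\in\cZ).
\end{equation}

For $Z=D$ we have $h(R|D)\approx\min\{40,h(U|D)\}$ and $h(U|D)\lesssim\lambda$. So \eqref{eq:WZ} gives $h(W|D)\approx h(U|D)$, that is, $h(U|D,W)\approx0$. Since also $h(R|W)=0$, we obtain $N_X(W)\approx0$.

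If $Z\in\{V\}\cup\cA\cup\cB$, then $h(R|Z)\ge h(R|V)\approx\min\{40,b\}$. So \eqref{eq:WZ} gives
\begin{equation}\label{eq:IZ}
I(Z;W)\lesssim\max\{(40-b)_+,\ \lambda-h(U|Z)\}.
\end{equation}
Inserting this into \eqref{eq:NY} and using \eqref{eq:T1} proves \eqref{eq:P2}.

For $Z=V$, \eqref{eq:IZ} reads $I(V;W)\lesssim(\lambda-b)_+$, so $N_Y(W)\gtrsim90-(\lambda-b)_+$. Also $h(U|V,W)\gtrsim(b-\lambda)_+$. Now \eqref{eq:T1} gives \eqref{eq:P1}.
\end{IEEEproof}

When $\sigma=46\le b$, the bounds \eqref{eq:Q0} and \eqref{eq:P1} give only $\Gamma\gtrsim45$, which corresponds to distance $\sqrt n$. The next lemma provides the extra gain. If $\rho$ is small, each value of $V$ is paired with few cells of $R_0$. We can then concentrate the image of a test vector by confining the vector to a small fraction of the cells of $R_0$.

\begin{lemma}\label{lem:P2}
Suppose that $\sigma\ge40$, $b\ge44$ and $b-\rho\gtrsim40$. Then
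\begin{equation}\label{eq:P3}
P\gtrsim90+\tfrac12\big(b-\max\{44,\ 40+\rho\}\big).
\end{equation}
\end{lemma}

\begin{IEEEproof}
Let $t=\min\{\sigma-40,\ \rho+2\}$. Choose, in this order,
\begin{itemize}
\item a $t$-hash $H_1$ of $R_0$, generic over every $Z\in\cZ$;
\item a label $R\in\cR$, generic over $(V,H_1)$ and over $(D,H_1)$ for every $D\in\cD$;
\item a $(\sigma-40-t)$-hash $H_2$ of $U$, generic over $(Z,H_1,R)$ for every $Z\in\cZ$.
\end{itemize}
Put $W=(H_1,R,H_2)$, so that $h(W)\lesssim\sigma$.

We first check that $N_X(W)\approx0$. For every $D$, \eqref{eq:basic} gives
\[
h(U|D,H_1)\approx\max\{h(U|D)-t,\ h(U|D,R_0)\}\lesssim\max\{\sigma-t,\ 6\}=\sigma-t .
\]
Genericity of $R$ gives $h(U|D,H_1,R)\lesssim\sigma-t-40$. Genericity of $H_2$ then gives $h(U|D,W)\approx0$. As $h(R|W)=0$, we have $N_X(W)\approx0$.

Next let $Z\in\{V\}\cup\cB$. Since $h(U|V,H_1)\ge b-\rho\gtrsim40$, we have
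\[
40\gtrsim h(R|Z,H_1)\ge h(R|V,H_1)\approx40 .
\]
The chain rule and the genericity of $H_1$ and $H_2$ now give
\begin{equation}\label{eq:WZ2}
h(W|Z)\approx\min\{h(H_1|Z)+\sigma-t,\ h(U|Z)\}\approx\min\{\sigma,\ \sigma-t+h(R_0|Z),\ h(U|Z)\}.
\end{equation}

For $Z=B$, \eqref{eq:RB} shows that $h(R_0|B)\gtrsim t$ and $h(U|B)\gtrsim\sigma$. Hence $I(B;W)\approx0$ for every $B$.

For $Z=V$, the right side of \eqref{eq:WZ2} is at least $\sigma-2$, because $t\le\rho+2$ and $b\ge44\ge\sigma-2$. Hence $I(A;W)\le I(V;W)\lesssim2$ for every $A$. By \eqref{eq:NY}, these two facts give $N_Y(W)\approx90$.

Finally, \eqref{eq:WZ2} also gives
\[
h(W|V)\lesssim\sigma-t+\rho=\max\{40+\rho,\ \sigma-2\}\le\max\{40+\rho,\ 44\}.
\]
Since $h(U|V,W)=b-h(W|V)$, inequality \eqref{eq:T1} yields \eqref{eq:P3}.
\end{IEEEproof}

\subsection{Combining the Bounds}

\begin{IEEEproof}[Proof of Theorem~\ref{thm:det}]
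We verify \eqref{eq:goal} in four cases. Recall that $\Gamma=P+Q-b$ and $\lambda=\max\{\sigma,40\}$.

\emph{Case 1: $\sigma\le42$ and $b\ge\lambda$.} By \eqref{eq:Q0} and \eqref{eq:P1},
\[
\Gamma\gtrsim90+\tfrac12(b-\lambda)+g(b-44)-b .
\]
The right side equals $46+\frac12(b-\lambda)\ge46$ if $b\le44$, and it equals $68-\frac12\lambda\ge47$ if $b\ge44$.

\emph{Case 2: $\sigma\le42$ and $b<\lambda$.} Here \eqref{eq:P1} gives $\Gamma\gtrsim90-\lambda+Q$. If $r\ge16$, then $Q\gtrsim-2$ by \eqref{eq:Q1}, and $\Gamma\gtrsim88-\lambda\ge46$.

Suppose instead that $r<16$. Then $\sigma\lesssim22$ by \eqref{eq:RB}, so $\lambda=40$. Also $Q\gtrsim r-18$ by \eqref{eq:Q1}. Thus $\Gamma\gtrsim32+r$, which suffices if $r\ge14$. For $r\le14$, we average $Q\gtrsim r-18$ with the bound $Q\gtrsim b-44$ from \eqref{eq:Q0}, and use \eqref{eq:P0}:
\[
\Gamma\gtrsim84-r+\tfrac12b+\tfrac12(r-18)+\tfrac12(b-44)-b=53-\tfrac12r\ge46 .
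\]

In the remaining two cases $\sigma>42$. Then $\lambda=\sigma$, and $r-16\gtrsim20$ by \eqref{eq:RB}. So \eqref{eq:Q1} implies
\begin{equation}\label{eq:Q1b}
Q\gtrsim\min\{\rho,20\}-2 .
\end{equation}

\emph{Case 3: $\sigma>42$ and $b\le44$.} If $\rho\ge20$, then $Q\gtrsim18$. Since $g(b-\sigma)-b\ge-46$, inequality \eqref{eq:P1} gives $\Gamma\gtrsim62$.

Otherwise $Q\gtrsim\rho-2$. We add $Q-b$ to each of the three terms in \eqref{eq:P2}.
\begin{itemize}
\item If $b\ge40$, the first term gives $90+Q-b\gtrsim46$ by \eqref{eq:Q0}. If $b<40$, it gives $50+Q\gtrsim48$.
\item The second term gives $92-\sigma+\min_Ah(U|A)+Q-b\gtrsim46$ by \eqref{eq:Q3}.
\item By \eqref{eq:RB}, the third term gives $90-\sigma+\min_Bh(U|B)+Q-b\gtrsim50+Q-\rho\gtrsim48$.
\end{itemize}
Hence $\Gamma\gtrsim46$.

\emph{Case 4: $\sigma>42$ and $b>44$.} Put $\gamma=Q-\frac12(b-44)$, so that $\gamma\gtrsim0$ by \eqref{eq:Q0}. Since $g(b-\sigma)\ge g(b-46)\ge\frac12(b-46)-1$, inequality \eqref{eq:P1} gives $\Gamma\gtrsim44+\gamma$. We may therefore assume $\gamma\le2$.

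Inequality \eqref{eq:Q2} says that $\min\{\sigma-16,b-44\}\lesssim4+2\gamma\le8$. As $\sigma-16>26$, this forces $b-44\lesssim4+2\gamma$. Consequently
\[
Q+2=2+\gamma+\tfrac12(b-44)\lesssim4+2\gamma\le8 .
\]
By \eqref{eq:Q1b} we conclude that $\rho\lesssim Q+2\lesssim4+2\gamma$. We also obtain
\[
b-\rho\gtrsim b-2-\gamma-\tfrac12(b-44)\ge40 .
\]
So Lemma~\ref{lem:P2} applies, and $\max\{44,40+\rho\}\lesssim44+2\gamma$. Therefore
\[
\Gamma\gtrsim90+\tfrac12(b-44-2\gamma)+\tfrac12(b-44)+\gamma-b=46 .
\]

This proves \eqref{eq:goal}. Each chain of inequalities above has an absolutely bounded number of steps, and taking a minimum or maximum over a family does not enlarge an additive error. The total error is thus at most $C\varepsilon$ with $C$ absolute. Since $T$ was arbitrary, $d(X,Y)\ge q^{46-C\varepsilon}$.
\end{IEEEproof}

\section{Probabilistic Analysis}
\label{sec:prob}

It remains to show that admissible systems exist. The point of the next lemma is that the number $m$ of exceptional maps does not depend on the size of the family. This is what allowed each family in Lemma~\ref{lem:generic} to be generic over all members of a smaller one.

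\begin{lemma}\label{lem:spread}
Fix $\varepsilon\in(0,1)$, $t\ge0$ and an integer $M$. Let $|\Omega|\le n$. Then $M$ independent uniformly random maps of length $t$ on $\Omega$ form a spreading family with probability $1-o(1)$.
\end{lemma}

\begin{IEEEproof}
Assume $n$ is so large that $q^\varepsilon\ge16$. Let $\Lambda\subseteq\Omega$ have size $s$ with $1\le s\le\lceil q^t\rceil$, and call $f$ \emph{bad} for $\Lambda$ if $|f(\Lambda)|<q^{-\varepsilon}s$.

Reveal the values of $f$ on $\Lambda$ one at a time. If $f$ is bad, then at least $s/2$ steps repeat an earlier value at a time when fewer than $q^{-\varepsilon}s$ distinct values have appeared. Given the past, each step does this with probability at most $q^{-\varepsilon}s/\lceil q^t\rceil\le q^{-\varepsilon}$. So $f$ is bad with probability at most
\[
2^sq^{-\varepsilon s/2}\le q^{-\varepsilon s/4}.
\]

There are at most $q^{90s}$ sets of size $s$, and $\varepsilon m/4\ge100$. The probability that some such set has $m$ bad maps is therefore at most
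\[
2^M\sum_{s\ge1}q^{90s}q^{-100s}=o(1).
\]
Outside this event, Definition~\ref{def:spread} holds for all sets of size at most $\lceil q^t\rceil$. For a larger set, apply it to any subset of size $\lceil q^t\rceil$.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem~\ref{thm:prob}]
The number of families and their sizes depend only on $\varepsilon$. By Lemma~\ref{lem:spread}, all of them are spreading with probability $1-o(1)$.

The size of a level set of $D$, $(D,R)$, $A$ or $f\in\cF$ is a binomial random variable. Its mean is at most $\mu=q^{46}$, $q^6$, $q^{16}$ or $2q^{40}$, respectively. By Chernoff's inequality it exceeds $2\mu$ with probability at most $e^{-\mu/3}\le e^{-q^6/3}$. There are $O_\varepsilon(n)$ such level sets, so a union bound completes the proof.
\end{IEEEproof}

\section{Conclusions and Discussion}

We have shown that invariance under sign changes does not keep the Banach--Mazur distance near $\sqrt n$. The permutation invariance in the theorem of \cite{TJ83} is therefore essential, even if one allows a loss of $n^{o(1)}$. The examples are simple fusion frame norms: for each fixed $\delta$, every coordinate lies in a bounded number of the sets that define them.

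We have not determined the growth of $\Delta_n$. Together with \cite{LS86}, Theorem~\ref{thm:main} gives
\[
n^{23/45-o(1)}\le\Delta_n\le n^{2/3+o(1)}.
\]
Our lengths and weights were chosen to keep the case analysis short, and we do not expect $23/45$ to be optimal. The reduction in Lemmas~\ref{lem:extract} and \ref{lem:tests} does not depend on these particular numbers, so better exponents can be sought by solving further finite systems of entropy inequalities.

\end{document}
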